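\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathcal A}
\newcommand{\pfend}{\hfill$\square$\bigskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\begin{document}

\title{\bf A Universal Orderable Group of Type $F_\infty$.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
{\def\thefootnote{}\footnote{2020 AMS Classification: 06F15, 20F60, 20F10, 20E06, 20J05.}}

\begin{abstract}
We prove Higman's Embedding Theorem for (two-sided) orderable groups. In fact one orderable group of type $F_\infty$ contains every recursively presented orderable group, in such a way that all orders extend.
\end{abstract}

\section{Introduction}

By an {\it order} on a group we mean a total order that is invariant under multiplication on both sides. A group is {\it orderable} if it has an order. It is of {\it type} $F_\infty$ if it has a classifying space with finitely many cells in each dimension; such a group is finitely presented.

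Bludov and Glass \cite{BG12} constructed a finitely presented orderable group with insoluble word problem, which settled Problem 3.29 of \cite{BGKM}. Later Darbinyan \cite{D} found a soluble orderable group on two generators that is recursively presented and has insoluble word problem. For two neighbouring classes there is a full analogue of Higman's Embedding Theorem \cite{Hi}: see \cite{G06} for lattice-ordered groups and \cite{BG09} for right-orderable groups. We know of no earlier analogue for two-sided orders. Higman's theorem itself has recently been strengthened. Bartholdi and Mikhailov \cite{BM} found, for each $n$, a group of type $F_n$ containing all recursively presented groups, and OpenAI \cite{OAI} found one of type $F_\infty$. These groups have torsion, so they are not orderable. We prove

\begin{theorem}\label{main}
There is an orderable group $T$ of type $F_\infty$ with the following property. Every countable recursively presented orderable group $H$ has an embedding in $T$ under which each order on $H$ is the restriction of an order on $T$.
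\end{theorem}

\begin{corollary}\label{cor}
A finitely generated group can be embedded in a finitely presented orderable group if and only if it is orderable and recursively presented. There is an orderable group of type $F_\infty$ with insoluble word problem.
\end{corollary}

The group $T$ contains $\Z^n$ for all $n$, so it cannot have a finite-dimensional classifying space. The order on $T$ has to depend on the one on $H$, since a countable ordered group realises only countably many orders of $\Z^2$. Our proof also shows that {\it every} countable orderable group embeds in an orderable group of type $FP_\infty$ (Theorem \ref{second}).

The proof runs as follows. We show that the HNN-extension in Higman's rope trick is orderable if it is taken over a relatively convex subgroup. Then, given any overgroup $\hat G$ of an orderable group $G$, we build such an HNN-extension that imitates part of the structure of $\hat G$. We do this twice. The first application imitates a finite presentation, and leads to a universal finitely presented orderable group $U$. The second imitates a finite system of commuting homomorphisms, and leads to an injective endomorphism $f$ of $U$ whose ascending HNN-extension $T$ is of type $F_\infty$. To order $T$ we need an order on $U$ preserved by $f$. We find it as the fixed point of a contraction on the set of orders of $U$.

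The use of a self-embedding of a universal group follows \cite{FZ}, \cite{BM} and \cite{OAI}. The use of commuting homomorphisms to obtain finiteness properties is due to \cite{BM} and \cite{OAI}, and descends from the mitoses of \cite{BDH}. Lemma \ref{idem} and Proposition \ref{torus} are arguments from \cite{OAI}; we include them because we need slightly different statements. What is new is the treatment of orders, in Sections \ref{rope}, \ref{first} and \ref{last} and Proposition \ref{W}.

\section{Preliminaries (Groups)}

We write $g^h=h^{-1}gh$. For HNN-extensions and Britton's Lemma, see \cite{LS}, Chapter IV. A countable group is {\it recursively presented} if it has a presentation on generators $c_1,c_2,\dots$ with a recursively enumerable set of relators. In a group with a chosen finite generating set, $|g|$ is the word length of $g$. A finitely generated subgroup $G$ of a finitely generated group $\hat G$ is {\it undistorted} if there is a constant $c$ with $|g|_G\le c|g|_{\hat G}$ for all $g\in G$. We use two known theorems.
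\medskip

\noindent{\bf Theorem A} (Higman \cite{Hi}, Ol'shanskii \cite{Ol}). {\it Every finitely generated recursively presented group is an undistorted subgroup of a finitely presented group.}
\medskip

\noindent{\bf Theorem B} (Bieri and Eckmann \cite{BE}, Wall; see \cite{Br}, Chapter VIII). {\it A finitely generated group $T$ is of type $FP_\infty$ if and only if $H_n(T,\prod_I\Z T)=0$ for all $n\ge1$ and all sets $I$. A finitely presented group of type $FP_\infty$ is of type $F_\infty$.}
\medskip

If homomorphisms $a,b:G\to H$ have images that commute elementwise, then $a\cdot b:g\mapsto a(g)b(g)$ is a homomorphism. Let $\A(G,H)$ be the abelian group with a generator $[a]$ for each homomorphism $a:G\to H$, and a relation
$$[a\cdot b]=[a]+[b]$$
for each such commuting pair. It is covariant in $H$ and contravariant in $G$, and the trivial homomorphism has class $0$. An equation in $\A(G,H)$ always follows from finitely many of the defining relations.

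\section{Preliminaries (Orderability)}

Subgroups and Cartesian products of orderable groups are orderable, and so are free products \cite{V}. Suppose that a normal subgroup $N$ of $K$ has an order invariant under conjugation by $K$, and that $K/N$ is ordered. Then $K$ has the {\it lexicographic} order: an element outside $N$ takes the sign of its image in $K/N$, and an element of $N$ keeps its sign.

A subgroup $H$ of $K$ is {\it relatively convex} if the set $H\backslash K$ of right cosets has a total order invariant under right multiplication by $K$. This is a one-sided notion; see \cite{ADS} for background.

\begin{lemma}\label{convex}
{\rm (i)} If $H$ is relatively convex in $J$, and $J$ in $K$, then $H$ is relatively convex in $K$.

{\rm (ii)} The preimage of a relatively convex subgroup under a homomorphism is relatively convex.

{\rm (iii)} A retract of an orderable group is relatively convex.
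\end{lemma}

{\it Proof}: (i) Put $Hg<Hg'$ if $Jg<Jg'$, or if $Jg=Jg'$ and $Hgg'^{-1}<H$ in $H\backslash J$.

(ii) The cosets of the preimage embed equivariantly in the cosets of the original subgroup.

(iii) If $K=N\rtimes H$, identify $Hn$ with $n\in N$. Then $N$ acts by right multiplication and $H$ by conjugation. Both actions preserve the restriction to $N$ of an order on $K$. \pfend

Let $X$ be a totally ordered set. Embed the free group $F(X)$ in the ring of non-commutative power series over $\Z$ by sending the generator indexed by $x$ to $1+x$. Order the monomials by degree and then lexicographically. Call $w\ne1$ positive if the first non-zero coefficient of $w-1$ is positive. This is the {\it Magnus order}. The sign of a word depends only on the relative order of the indices that occur in it. In particular, the Magnus order is invariant under order-preserving permutations of $X$.

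\begin{lemma}\label{centr}
Let $H$ be relatively convex in an orderable group $K$. Then $\langle K,t;\ h^t=h\ (h\in H)\rangle$ is orderable.
\end{lemma}

{\it Proof}: This group is $F(X)\rtimes K$, where $X=H\backslash K$ and the free generator indexed by $Hk$ is $t^k$. Give $F(X)$ the Magnus order and use the lexicographic order. \pfend

Ordering the conjugates of a stable letter by means of an order on cosets is also the starting point of \cite{BG12}.

\begin{lemma}\label{double}
Let $\Delta$ and $\Gamma$ be relatively convex subgroups of an orderable group $K_0$. Let $K=K_0*_\Delta K_0'$ be the double of $K_0$ along $\Delta$, and let $\Gamma'$ be the copy of $\Gamma$ in $K_0'$. Then $K$ is orderable and $\langle\Gamma,\Gamma'\rangle$ is relatively convex in $K$.
\end{lemma}

{\it Proof}: By Britton's Lemma, $K$ is the subgroup $\langle K_0,K_0^t\rangle$ of
$$K_1=\langle K_0,t;\ \delta^t=\delta\ (\delta\in\Delta)\rangle=F(X)\rtimes K_0,\qquad X=\Delta\backslash K_0 .$$
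The group $K_1$ is orderable by Lemma \ref{centr}. Let $X_0\subseteq X$ be the $\Gamma$-orbit of the coset $\Delta$, and consider the chain
$$K_1\ \ge\ F(X)\rtimes\Gamma\ \ge\ F(X_0)\rtimes\Gamma=\langle\Gamma,t\rangle\ \ge\ \langle\Gamma^{t^i}:i\in\Z\rangle\ \ge\ \langle\Gamma,\Gamma^t\rangle .$$
The second term is the preimage of $\Gamma$ under $K_1\to K_0$. The third is a retract of the second: kill the generators indexed by $X\setminus X_0$. It has the presentation $\langle\Gamma,t;\ \delta^t=\delta\ (\delta\in\Gamma\cap\Delta)\rangle$, and the fourth term is the kernel of its map onto $\Z$ given by the exponent sum of $t$. So the fourth term is the free product of the groups $\Gamma^{t^i}$ with the one subgroup $\Gamma\cap\Delta$ amalgamated. It retracts onto the fifth: for $i\neq1$ send $\gamma^{t^i}$ to $\gamma$. By Lemma \ref{convex}, $\langle\Gamma,\Gamma^t\rangle$ is relatively convex in $K_1$, and hence in $K$. \pfend

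\begin{lemma}\label{godel}
From an enumeration of a set $\mathcal R$ of words in $x_1,\dots,x_m$ one can uniformly enumerate a set $\mathcal R^*$ such that $\langle\bar x;\mathcal R^*\rangle$ is orderable, and equals $\langle\bar x;\mathcal R\rangle$ whenever the latter is orderable.
\end{lemma}

{\it Proof}: Let $\mathcal R^*$ consist of the words $w$ for which $w=1$ can be deduced in first-order logic from the axioms of ordered groups and the equations $r=1$ ($r\in\mathcal R$). By the Completeness Theorem, $\mathcal R^*$ is the intersection of the normal subgroups of $F(\bar x)$ that contain $\mathcal R$ and have orderable quotient. So $F(\bar x)/\mathcal R^*$ embeds in a Cartesian product of orderable groups. \pfend

We shall need to know how an extended order depends on the original one. Let $G\le E$ be finitely generated orderable groups. We call $G$ {\it tame} in $E$, with constant $c$, if one can assign to each order on $G$ an order on $E$ extending it, so that the sign of $e\in E$ depends only on the signs of the elements $g\in G$ with $|g|_G\le c|e|_E$. A change of finite generating sets only changes $c$.

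\section{Ordering the rope trick}\label{rope}

Let $L$ be a subgroup of $K$ and let $\varphi:L\to G$ be a surjective homomorphism. Higman's rope trick (\cite{LS}, IV.7) uses the HNN-extension
$$E(K,L,\varphi)=\langle K\times G,\ s;\ \ l^s=l\varphi(l)\ \ (l\in L)\rangle .$$
It is generated by $K$ and $s$. When $K$ is finitely generated, we measure length in $E(K,L,\varphi)$ using $s$ and the generators of $K$.

\begin{proposition}\label{order}
Let $K$ and $G$ be orderable, with $K$ finitely generated and $L$ relatively convex in $K$. Then each order on $G$ extends to an order on $E=E(K,L,\varphi)$. The extensions can be chosen so that the sign of $e\in E$ depends only on the signs of the elements $\varphi(l)$ with $l\in L$ and $|l|_K\le2|e|$.
\end{proposition}

{\it Proof}: Fix an order on $K$ and an invariant order on $X=L\backslash K$. Killing $G$ gives a homomorphism $\eta$ from $E$ onto
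$$Q=\langle K,s;\ l^s=l\ (l\in L)\rangle=V\rtimes K .$$
Here $V$ is free on elements $s_x$ ($x\in X$), with $s_L=s$ and $s_x^k=s_{xk}$. Order $Q$ by Lemma \ref{centr}. The group $Q$ acts on the ordered set $V$, preserving the order, by $v\cdot s=vs$ and $v\cdot k=v^k$. None of this involves the order on $G$.
\medskip

{\it Step 1: an action of $E$.} Choose representatives $r_x$ of the cosets $x\in X$, with $r_L=1$. For $v\in V$ and $k\in K$, put
$$c(v,k)=\begin{cases}\varphi(r_xkr_{xk}^{-1})&\text{if the reduced word $v$ begins with }s_x^{-1},\\ 1&\text{if $v=1$ or $v$ begins with some }s_x.\end{cases}$$
Then $c(v,kk')=c(v,k)c(v^k,k')$. Let $K$, $s$ and $G$ act on $G\times V$ by
$$(h,v)k=(h\,c(v,k),v^k),\qquad (h,v)s=(h,vs),$$
$$(h,1)g=(hg,1),\qquad (h,v)g=(h,v)\quad(v\ne1).$$
The actions of $K$ and $G$ commute. For $l\in L$ we have
$$(h,v)s^{-1}ls=(h\,c(vs^{-1},l),v^l).$$
If $v\ne1,s$, then $v$ and $vs^{-1}$ begin with the same letter, so $c(vs^{-1},l)=c(v,l)$. If $v=s$, both of these values are $1$. If $v=1$, then $c(vs^{-1},l)=\varphi(l)$. In each case $s^{-1}ls$ acts as $l\varphi(l)$. So $E$ acts on $G\times V$.

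Let $P$ be the image of $E$ in $\mathrm{Sym}(G\times V)\times Q$, and let $D$ be the kernel of $P\to Q$. Note that $K\times G$ embeds in $P$. Each $d\in D$ acts by $(h,v)\mapsto(hd_v,v)$, and is determined by its {\it coordinates} $d_v\in G$.
\medskip

{\it Step 2: the coordinates.} Let $d\in D$ be given by a word $w$ of length $r$ in $s$ and the generators of $K$. We claim that only finitely many $d_v$ are non-trivial, and that each $d_v$ is conjugate in $G$ to some $\varphi(l)$ with $|l|_K\le r$.

Follow the point $v$ as the letters of $w$ are applied. It makes a closed walk in $V$, and $d_v$ is the product of the values of $c$ met on the way. As long as the walk avoids $1$, a letter $s^{\pm1}$ does not change the first letter of the current point, and a letter $k\in K$ changes it from $s_x^{\pm1}$ to $s_{xk}^{\pm1}$.

Suppose that the walk never visits $1$, as is the case for all but finitely many $v$. Then $d_v=c(v,k)$, where $k$ is the product of the $K$-letters of $w$. This product is the image of $\eta(w)=1$ under $Q\to K$. So $d_v=1$.

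Otherwise, permute $w$ cyclically so that the walk starts at $1$; this conjugates the product. Cut the walk at its visits to $1$. A $K$-letter applied at $1$ contributes nothing, and neither does an excursion that starts with $s$. An excursion that starts with $s^{-1}$ must return to $1$ from the point $s^{-1}$. Hence the product $l_i$ of its $K$-letters lies in $L$, and it contributes $c(s^{-1},l_i)=\varphi(l_i)$. The whole product is $\varphi(l_1l_2\cdots)$, and $|l_1l_2\cdots|_K\le r$. This proves the claim.
\medskip

{\it Step 3: ordering $P$ and $L\backslash P$.} Take an order on $G$. Give $d\in D\setminus\{1\}$ the sign of $d_v$, where $v$ is the greatest point with $d_v\ne1$. Conjugation by an element of $P$ permutes the coordinates in an order-preserving way and conjugates their values. So this order on $D$ is $P$-invariant, and we order $P$ lexicographically. The result extends the order on $G$.

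Let $J=D\rtimes K$ be the preimage in $P$ of the retract $K$ of $Q$. Apply the proof of Lemma \ref{convex} to the chain $L\le K\le J\le P$. We obtain an invariant order on $L\backslash P$ in which $Lu$ is compared with $L$ as follows. If $u\notin J$, use the order on $K\backslash Q$. If $u=kd$ with $k\in K$ and $1\ne d\in D$, use the sign of $d$. If $u\in K$, use the order on $X$.
\medskip

{\it Step 4: ordering $E$.} By Lemma \ref{centr}, the group
$$P^*=\langle P,\tau;\ l^\tau=l\ (l\in L)\rangle=F(L\backslash P)\rtimes P$$
is ordered. Let $\bar s$ be the image of $s$ in $P$. Map $E$ to $P^*$ by the identity on $K\times G$ and by $s\mapsto\tau\bar s$. For $a\in K\times G$, the word $s^{-1}as$ goes to $\bar s^{-1}(\tau^{-1}a\tau)\bar s$ and the word $sas^{-1}$ goes to $\tau(\bar sa\bar s^{-1})\tau^{-1}$. Moreover $\bar sa\bar s^{-1}\in L$ if and only if $a=l\varphi(l)$ for some $l\in L$. So reduced sequences go to reduced sequences, and the map is injective by Britton's Lemma. This gives an order on $E$ extending the one on $G$.

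Finally, let $w$ be a shortest word for $e\in E$. If $e$ has non-trivial image in $P$, its sign is decided either in $Q$ or by one coordinate, and Step 2 applies. If not, $e$ is a word in the free generators $\tau^p$, where $p$ runs over the images of terminal segments of $w$. Its sign depends only on the relative order of the cosets $Lp$. By invariance, that is determined by comparing $Lu$ with $L$ for subwords $u$ of $w$. The order on $G$ enters such a comparison only when $\eta(u)=k\in K$, and then only through the sign of $k^{-1}u\in D$. Since $k$ is obtained from $u$ by deleting the letters $s^{\pm1}$, the element $k^{-1}u$ is given by a word of length at most $2|e|$. Again Step 2 applies. \pfend

\begin{corollary}\label{three}
Let $C$ be an orderable group with generators $c_1,c_2,\dots$. Then $C$ lies in a three-generator group $C^+$, which is recursively presented if $C$ is recursively presented on these generators. Each order on $C$ extends to $C^+$ so that the sign of $e\in C^+$ depends only on the signs of the products $c_{n_1}^{\pm1}\cdots c_{n_r}^{\pm1}$ with $n_1+\dots+n_r\le|e|$.
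\end{corollary}

{\it Proof}: Let $K$ be free on $a,b$, and put $a_i=a^{b^i}$ and $w_n=a_na_{-n}$ ($n\ge1$). The $w_n$ are part of a free basis of the normal closure of $a$. So they generate a relatively convex subgroup $L$ of $K$, by Lemma \ref{convex}. Put $\varphi(w_n)=c_n$ and $C^+=E(K,L,\varphi)$. Eliminating $c_n=w_n^{-1}w_n^s$ gives a presentation of $C^+$ on $a,b,s$.

A reduced word $l=w_{n_1}^{\pm1}\cdots w_{n_r}^{\pm1}$ is also reduced as a word in the $a_i$. Hence the middle part $ab^{2n}a$ of each $w_n=b^{-n}ab^{2n}ab^{-n}$ survives free reduction in $K$, and $|l|_K\ge2(n_1+\dots+n_r)$. Now apply Proposition \ref{order}. \pfend

\section{The first part of the construction: finite presentations}\label{first}

Suppose that we are given finitely generated groups and homomorphisms
\begin{equation}\label{data}
\alpha,\beta:\Theta\to A,\qquad \pi:A\to\hat G,\qquad\text{with}\quad\pi\alpha=\pi\beta,
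\end{equation}
and a retract $B$ of $A$. Assume that $\Theta$, $A$ and $G=\pi(B)$ are orderable, and that $G$ is undistorted in $\hat G$. We do {\it not} assume that $\hat G$ is orderable. Put
$$K_0=\Theta\times A\times A,\qquad\Delta=\{(\theta,\alpha(\theta),\beta(\theta)):\theta\in\Theta\},\qquad\Gamma=\Theta\times B\times1,$$
$$K=K_0*_\Delta K_0',\qquad L=\langle\Gamma,\Gamma'\rangle .$$
Define $\rho:K\to\hat G$ by
$$\rho(\theta,a,b)=\pi(a)\ \text{ on }K_0,\qquad\rho(\theta,a,b)=\pi(b)\ \text{ on }K_0'.$$
The two formulae agree on $\Delta$ by (\ref{data}). We have $\rho(\Gamma)=G$ and $\rho(\Gamma')=1$. Let $\varphi:L\to G$ be the restriction of $\rho$, and let $E=E(K,L,\varphi)$.

\begin{lemma}\label{transfer}
The group $E$ is orderable and $G$ is tame in $E$.
\end{lemma}

{\it Proof}: Both $\Delta$ and $\Gamma$ are retracts of the orderable group $K_0$. By Lemmas \ref{convex} and \ref{double}, $K$ is orderable and $L$ is relatively convex in $K$. Since $\rho$ is defined on all of $K$ and $G$ is undistorted in $\hat G$, there is a constant $c$ with $|\varphi(l)|_G\le c|l|_K$ for all $l\in L$. Apply Proposition \ref{order}. \pfend

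The coordinate $\Theta$ is what makes $\Delta$ a retract. In the next proof, the image of $\Delta$ in $A\times A$ is Mihailova's fibre product \cite{Mi}, which need not be relatively convex.

\begin{proposition}\label{higman}
Every finitely generated recursively presented orderable group $G$ is a tame subgroup of a finitely presented orderable group.
\end{proposition}

{\it Proof}: By Theorem A, $G$ is undistorted in a group
$$\hat G=\langle x_1,\dots,x_k;\ u_1=\dots=u_n=1\rangle .$$
We may assume that $x_1,\dots,x_m$ generate $G$. Let $A=F(x_1,\dots,x_k)$ and $B=F(x_1,\dots,x_m)$, and let $\pi:A\to\hat G$ be the natural map. Let $\Theta=A*F(y_1,\dots,y_n)$. Let $\alpha$ and $\beta$ be the identity on $A$, with $\alpha(y_j)=u_j$ and $\beta(y_j)=1$. Then (\ref{data}) holds and
\begin{equation}\label{ker}
\alpha(\ker\beta)=\ker\pi .
\end{equation}
By Lemma \ref{transfer}, it remains to show that $E$ is finitely presented.

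The group $K$ is finitely presented. Write $z_1,\dots,z_m$ for the generators of the direct factor $G$ of $K\times G$. Then $E$ is defined by the relations of $K$, by finitely many relations making the $z_i$ commute with $K$, by the relations
\begin{equation}\label{srel}
\gamma^s=\gamma\,w(\bar z),\qquad(\gamma')^s=\gamma'\qquad\text{for }\gamma=(\theta,w,1)
\end{equation}
in a finite generating set of $\Gamma$, and by the relations $w(\bar z)=1$ for $w\in B\cap\ker\pi$.

The last family is redundant. Indeed, the other relations imply (\ref{srel}) for all $\gamma\in\Gamma$, as both sides of each equation are homomorphic in $\gamma$. If $w\in B\cap\ker\pi$, then by (\ref{ker}) there is $\theta$ with $\gamma=(\theta,w,1)\in\Gamma\cap\Delta$. So $\gamma=\gamma'$ in $K$, and (\ref{srel}) gives $w(\bar z)=1$. \pfend

\section{The second part of the construction: the group $W$}

We first ignore orders. The next lemma uses the matrix algebras of \cite{OAI}, Sections 3 and 4.

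\begin{lemma}\label{idem}
Every finitely generated group $G$ is an undistorted subgroup of a finitely generated group $\hat G$ such that the inclusion has class $0$ in $\A(G,\hat G)$.
\end{lemma}

{\it Proof}: Let $p$ be a prime, and let $R$ be the endomorphism ring of an $\F_p$-vector space of countably infinite dimension. For an idempotent $e\in R$, the formula $j_e(g)=1-e+eg$ defines a homomorphism from $G$ to the unit group of the group ring $RG$. If $ee'=e'e=0$, then $j_e$ and $j_{e'}$ have commuting images and $j_{e+e'}=j_e\cdot j_{e'}$. So the classes $z(e)=[j_e]$ are additive on orthogonal idempotents. We show that $pz(1)=0$.

Work first in a subring isomorphic to $M_3(\F_p)$. Its idempotents of rank one are the products $u\lambda$ of a column $u$ and a row $\lambda$ with $\lambda u=1$. Fix $u$ and $\lambda$, and put $\zeta(v)=z((u+v)\lambda)-z(u\lambda)$ for $v\in\ker\lambda$. If $v,w\in\ker\lambda$ are linearly independent, choose a row $\mu$ with $\mu v=1$ and $\mu u=\mu w=0$. For $u'=u$ and for $u'=u+w$, both sides of
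$$u'\lambda+v\mu=(u'+v)\lambda+v(\mu-\lambda)$$
are sums of orthogonal idempotents. Comparing the two cases gives $\zeta(v+w)=\zeta(v)+\zeta(w)$. If $v,v'$ lie on one line and $w$ is off that line, it follows that
$$\zeta(v+v')+\zeta(w)=\zeta(v)+\zeta(v'+w)=\zeta(v)+\zeta(v')+\zeta(w).$$
So $\zeta$ is additive, and $p\zeta=0$. Thus $pz(u\lambda)$ does not change when $u$ is varied with $\lambda$ fixed. By transposition, it does not change when $\lambda$ is varied with $u$ fixed. Passing along the matrix units $e_{11}$, $e_{11}+e_{21}$, $e_{12}+e_{22}$, $e_{22}$, we get $pz(e_{11})=pz(e_{22})$.

Hence $pz(e)=pz(e')$ whenever $e,e'\in R$ are orthogonal idempotents and $e$, $e'$, $1-e-e'$ all have infinite rank. Write $1=e_1+e_2+e_3+e_4$ with the $e_i$ orthogonal and of infinite rank. The four elements $pz(e_i)$ are equal to each other and to $pz(e_1+e_2)$. So they are $0$, and $pz(1)=0$.

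Only finitely many idempotents were used. Let $G_p$ be generated by the corresponding groups $j_e(G)$, and identify $G$ with $j_1(G)$. As generators of $G_p$ take the $j_e(x)$, with $x$ a generator of $G$. A product of $r$ of these and their inverses is supported on elements of $G$ of length at most $r$. So $G$ is undistorted in $G_p$, and $p$ kills the class of the inclusion. In $\hat G=(G_2)_3$, the class of the inclusion of $G$ is killed by both $2$ and $3$. \pfend

\begin{proposition}\label{W}
Every finitely generated orderable group $G$ is a tame subgroup of a finitely generated orderable group $W$ such that the inclusion has class $0$ in $\A(G,W)$. The group $W$ is obtained from a free product of finitely many copies of $G$ by adding finitely many generators and relations.
\end{proposition}

{\it Proof}: Take $\hat G$ from Lemma \ref{idem}. In the free abelian group on $\mathrm{Hom}(G,\hat G)$, the inclusion is equal to a sum
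$$\sum_{j=1}^n\varepsilon_j\,(a_j\cdot b_j-a_j-b_j),$$
where $\varepsilon_j=\pm1$ and $a_j,b_j$ have commuting images. Let $A$ be the free product of a copy $B$ of $G$ and $n$ copies of $G\times G$. Define $\pi:A\to\hat G$ as the inclusion on $B$, and as $(g,h)\mapsto a_j(g)b_j(h)$ on the $j$th copy of $G\times G$. Let $i:G\to B$ be the identification, and let $l_j,r_j:G\to A$ be the two factors of the $j$th copy. The formal sum
$$i-\sum_j\varepsilon_j\,(l_j\cdot r_j-l_j-r_j)$$
becomes zero on composing with $\pi$. So it can be written as $\sum_{m}(p_m-q_m)$, for finitely many homomorphisms $p_m,q_m:G\to A$ with $\pi p_m=\pi q_m$. Therefore
\begin{equation}\label{pq}
[i]=\sum_m([p_m]-[q_m])\quad\text{in }\A(G,A).
\end{equation}

Let $\Theta$ be a free product of copies of $G$, two for each $m$, with inclusions $\theta_m$ and $\psi_m$. Define $\alpha,\beta:\Theta\to A$ by
$$\alpha\theta_m=p_m,\qquad\beta\theta_m=\alpha\psi_m=\beta\psi_m=q_m .$$
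Then (\ref{data}) holds. Let $W$ be the resulting group $E$ of Section \ref{first}. It is orderable and $G$ is tame in it, by Lemma \ref{transfer}. Its presentation has the stated form because $\Delta$ and $L$ are finitely generated.

Write homomorphisms $G\to K_0$ as triples, and let
$$y=[(1,i,1)]+\sum_m\big([(\theta_m,1,1)]-[(\psi_m,1,1)]\big)\in\A(G,\Gamma).$$
By (\ref{pq}), the image of $y$ in $\A(G,K_0)$ is
$$\sum_m\big([(\theta_m,p_m,q_m)]-[(\psi_m,q_m,q_m)]\big).$$
All the homomorphisms in this sum take values in $\Delta$. So $y$ and its copy $y'\in\A(G,\Gamma')$ have the same image in $\A(G,K)$. Put $x=y-y'\in\A(G,L)$. Then $x$ maps to $0$ in $\A(G,K)$, while $\varphi_*(x)=[\mathrm{id}_G]$.

For every homomorphism $h:G\to L$, the conjugate of $h$ by $s$ is $h\cdot(\varphi h)$. So in $\A(G,W)$, conjugation by $s$ takes the image of $x$ to the sum of the images of $x$ and $\varphi_*(x)$. The image of $x$ is $0$. Hence so is that of $\varphi_*(x)$, which is the class of the inclusion. \pfend

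\section{Ascending HNN-extensions}

The following is the ascending-torus theorem of \cite{OAI}, with an arbitrary reason for the vanishing of $[f]$ in place of the particular diagrams used there. The proof follows theirs; see also \cite{BM}.

\begin{proposition}\label{torus}
Let $f$ be an injective endomorphism of a finitely generated group $U$, with $[f]=0$ in $\A(U,U)$. Then
$$T=\langle U,t;\ u^t=f(u)\ (u\in U)\rangle$$
is of type $FP_\infty$. If $U$ is finitely presented, $T$ is of type $F_\infty$.
\end{proposition}

{\it Proof}: Let $S$ range over the finite symmetric subsets of $U$ that contain $1$. Let $R_S$ be the simplicial set of tuples $(u_0,\dots,u_q)$ with all $u_i^{-1}u_j\in S$, and let $C_*^S$ be its normalised chain complex. Each $C_q^S$ is a finitely generated free left $\Z U$-module. The union $C_*$ of the $C_*^S$ is a free resolution of $\Z$. We first prove by induction on $n$:
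\begin{quote}
$(*)_n$ For each $S$ there are $k$ and $S'$ such that $f^k$ maps $R_S$ into $R_{S'}$ and induces the zero map on reduced homology in degree $n$.
\end{quote}
For $n=0$, take $k=0$ and let $S'\supseteq S$ generate $U$.

Let $n\ge1$. Let $\epsilon$ be the chain map that sends every vertex to $(1)$ and vanishes in positive degrees. There are a power $F$ of $f$, a set $S_1$ with $F(S)\subseteq S_1$, and additive maps $h_q:C_q^S\to C_{q+1}^{S_1}$ ($0\le q<n$) such that
$$\partial h_q+h_{q-1}\partial=F-\epsilon\quad\text{in degree }q,\qquad h_{-1}=0 .$$
Indeed, once $h_0,\dots,h_{q-1}$ are found, $F-\epsilon-h_{q-1}\partial$ takes each $q$-simplex to a reduced cycle. Compose all the maps with the power of $f$ given by $(*)_q$, enlarge $S_1$ accordingly, and define $h_q$ by filling these cycles. Put $h_q=0$ for $q\ge n$. The chain map $F'=F-\partial h-h\partial$ equals $\epsilon$ in degrees below $n$, and agrees with $F$ on $n$-cycles.

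Let $z\in C_n^S$ be a cycle, and let $\mathcal D$ be the Alexander--Whitney diagonal. In $C_*^{S_1}\otimes C_*^{S_1}$, the cycle $\mathcal DFz=(F\otimes F)\mathcal Dz$ is homologous to
$$(F'\otimes F')\mathcal Dz=Fz\otimes(1)+(1)\otimes Fz .$$
By the Eilenberg--Zilber Theorem, the image of $Fz$ under the diagonal map into $R_{S_1}\times R_{S_1}$ is therefore homologous to the sum of its images under the inclusions of the two factors. If endomorphisms $a,b$ of $U$ have commuting images, then $(u,v)\mapsto a(u)b(v)$ maps $R_{S_1}\times R_{S_1}$ into $R_{S'}$ for all large $S'$. Hence
$$(a\cdot b)Fz\ \text{ is homologous to }\ aFz+bFz\ \text{ in }R_{S'},$$
where $S'$ does not depend on $z$. The equation $[f]=0$ follows from finitely many such pairs $a,b$. So for one $S'$, all the cycles $fFz$ bound in $R_{S'}$. This proves $(*)_n$.

Now let $M=\prod_I\Z T$, as a right $\Z T$-module. The Bass--Serre tree of $T$ gives an exact sequence
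$$0\to\Z[T/U]\xrightarrow{\,1-\tau\,}\Z[T/U]\to\Z\to0,\qquad\tau(gU)=gtU,$$
and hence an exact sequence
$$H_n(U,M)\xrightarrow{1-\Phi}H_n(U,M)\to H_n(T,M)\to H_{n-1}(U,M)\xrightarrow{1-\Phi}H_{n-1}(U,M).$$
Here $\Phi$ is induced by $m\otimes c\mapsto mt\otimes f(c)$ on $M\otimes_UC_*$. As $U$ is finitely generated, $H_0(U,M)=\prod_I\Z[T/U]$, and $1-\Phi$ is injective on this group.

Let $n\ge1$. A class in $H_n(U,M)$ is represented by a cycle in
$$M\otimes_UC_*^S=\prod_I(\Z T\otimes_UC_*^S)$$
for some $S$. Each of its components is a finite sum $\sum_jg_j\otimes z_j$, with the $g_j$ in distinct cosets $g_jU$ and the $z_j$ cycles in $C_n^S$. Take $k$ and $S'$ from $(*)_n$. Then every $\sum_jg_jt^k\otimes f^k(z_j)$ bounds in $\Z T\otimes_UC_*^{S'}$. Since $S'$ is the same for all components, $\Phi^k$ kills the class. Thus $\Phi$ is locally nilpotent on $H_n(U,M)$, and $1-\Phi$ is bijective.

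It follows that $H_n(T,M)=0$ for all $n\ge1$. If $U$ is finitely presented, then so is $T$. Theorem B completes the proof. \pfend

\section{The group $T$ and its orders}\label{last}

List effectively all recursively enumerable presentations on finitely many generators, repeating each infinitely often. Apply Lemma \ref{godel} to each, and let $C$ be the restricted direct product of the resulting groups. Number the generators of the successive factors consecutively as $c_1,c_2,\dots$. Then $C$ is orderable and recursively presented. Every finitely generated recursively presented orderable group occurs infinitely often as a factor, each time with the same generating set.

By Corollary \ref{three} and Proposition \ref{higman}, we have
$$C\le C^+\le U,$$
where $U$ is finitely presented and orderable, and $C^+$ is tame in $U$, say with constant $\kappa_1$. Apply Proposition \ref{W} to $U$. We get a recursively presented orderable group $W$ in which $U$ is tame, say with constant $\kappa_2$. Choose an integer $N\ge2\kappa_1\kappa_2$. Identify $W$, with its generating set, with a factor of $C$ whose generators $c_n$ all have $n\ge N$. Let $f$ be the composite embedding
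$$f:\ U\to W\to C\to C^+\to U,$$
and define
$$T=\langle U,t;\ u^t=f(u)\ (u\in U)\rangle .$$
The first arrow has class $0$ in $\A(U,W)$, so $[f]=0$ in $\A(U,U)$. Proposition \ref{torus} gives

\begin{proposition}\label{p1}
The group $T$ is of type $F_\infty$.
\end{proposition}

Let $H$ be a countable recursively presented orderable group. Identify $H^+$ with a factor of $C$ other than $W$. This embeds $H$ in $U$, and so in $T$.

\begin{proposition}\label{p2}
Every order on $H$ extends to an order on $T$.
\end{proposition}

{\it Proof}: Extend the given order to $H^+$, and fix orders on all the remaining factors of $C$ except $W$. Given an order $<$ on $U$, construct a new order $\sigma(<)$ on $U$ in four steps. Extend $<$ to $W$ by tameness. Order $C$ by giving each element the sign of its first non-trivial coordinate. Extend to $C^+$ by Corollary \ref{three}. Extend to $U$ by tameness. Then:

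(a) $\sigma(<)$ induces the given order on $H$;

(b) $u$ is positive for $<$ if and only if $f(u)$ is positive for $\sigma(<)$;

(c) the sign of $u$ for $\sigma(<)$ depends only on the signs for $<$ of the elements of length at most $|u|/2$.

The first two are clear. For (c), the sign of $u$ depends only on the signs of elements of $C^+$ of length at most $\kappa_1|u|$. These depend only on the signs of products $c_{n_1}^{\pm1}\cdots c_{n_r}^{\pm1}$ with $\sum n_i\le\kappa_1|u|$. The $W$-coordinate of such a product has length at most $\kappa_1|u|/N$. Its sign depends only on the signs for $<$ of elements of length at most $\kappa_1\kappa_2|u|/N\le|u|/2$.

Let $<_0$ be any order on $U$, and let $<_{k+1}$ be $\sigma(<_k)$. By (c) and induction, $<_k$ and $<_{k+1}$ give the same sign to every element of length less than $2^k$. So each element has an eventual sign, and these signs define an order $<$ on $U$. By (c) again, $\sigma(<)$ is equal to $<$. By (a) and (b), this order extends the one on $H$ and is preserved by $f$.

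The kernel of the exponent sum map $T\to\Z$ is the ascending union of the groups $t^kUt^{-k}$ ($k\ge0$). Give $t^kut^{-k}$ the sign of $u$. As $f$ preserves $<$, this is a well-defined order on the kernel, and it is invariant under conjugation by $t$. The lexicographic order on $T$ is the required extension. \pfend

Taking $H$ trivial shows that $T$ is orderable. So Propositions \ref{p1} and \ref{p2} prove Theorem \ref{main}.

The first statement of Corollary \ref{cor} follows, because finitely generated subgroups of finitely presented groups are recursively presented. For the second, let $Y$ be a recursively enumerable set of positive integers that is not recursive. Let $H$ be the abelian group on $c_1,c_2,\dots$ with the relations $c_n=1$ ($n\in Y$). In $H^+$, the word $w_n$ commutes with $s$ if and only if $n\in Y$. So the finitely generated subgroup $H^+$ of $T$ has insoluble word problem, and hence so does $T$.
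\bigskip

If we ask only for type $FP_\infty$, no recursiveness is needed. This gives the orderable form of the embedding theorems of Leary \cite{Le} and of Bartholdi and Mikhailov \cite{BM}.

\begin{theorem}\label{second}
Every countable orderable group $H$ can be embedded in an orderable group of type $FP_\infty$ in such a way that every order on $H$ extends.
\end{theorem}

{\it Proof}: Choose an oracle relative to which $H$ is recursively presented. Repeat this section with all enumerations taken relative to the oracle, omitting Proposition \ref{higman} and putting $U=C^+$ and $\kappa_1=1$. By Proposition \ref{W}, the group $W$ is recursively presented relative to the oracle, so it still occurs infinitely often as a factor of $C$. Proposition \ref{torus} shows that $T$ is of type $FP_\infty$, and the proof of Proposition \ref{p2} is unchanged. \pfend

\begin{thebibliography}{99}

\bibitem{ADS} Y. Antol\'in, W. Dicks and Z. \v Suni\'c, Left relatively convex subgroups, in {\it Topological Methods in Group Theory}, London Math. Soc. Lecture Note Series 451, Cambridge University Press, 2018.

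\bibitem{BM} L. Bartholdi and R. Mikhailov, Every countable group embeds in a group of type $FP_n$, arXiv:2609.37562.

\bibitem{BDH} G. Baumslag, E. Dyer and A. Heller, The topology of discrete groups, {\it J. Pure Appl. Algebra} 16 (1980), 1--47.

\bibitem{BE} R. Bieri and B. Eckmann, Finiteness properties of duality groups, {\it Comment. Math. Helv.} 49 (1974), 74--83.

\bibitem{BG09} V. V. Bludov and A. M. W. Glass, Word problems, embeddings, and free products of right-ordered groups with amalgamated subgroup, {\it Proc. London Math. Soc.} 99 (2009), 585--608.

\bibitem{BG12} V. V. Bludov and A. M. W. Glass, A finitely presented orderable group with insoluble word problem, arXiv:1008.0507.

\bibitem{BGKM} V. V. Bludov, A. M. W. Glass, V. M. Kopytov and N. Ya. Medvedev, Unsolved problems in ordered and orderable groups, arXiv:0906.2621.

\bibitem{Br} K. S. Brown, {\it Cohomology of Groups}, Springer, 1982.

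\bibitem{D} A. Darbinyan, Computability, orders, and solvable groups, {\it J. Symbolic Logic} 85 (2020), 1588--1598.

\bibitem{FZ} F. Fournier-Facio and M. C. B. Zaremsky, Finiteness properties and Higman's rope trick, arXiv:2607.21727.

\bibitem{G06} A. M. W. Glass, Sublattice subgroups of finitely presented lattice-ordered groups, {\it J. Algebra} 301 (2006), 509--530.

\bibitem{Hi} G. Higman, Subgroups of finitely presented groups, {\it Proc. Roy. Soc. London Ser. A} 262 (1961), 455--475.

\bibitem{Le} I. J. Leary, Subgroups of almost finitely presented groups, {\it Math. Ann.} 372 (2018), 1383--1391.

\bibitem{LS} R. C. Lyndon and P. E. Schupp, {\it Combinatorial Group Theory}, Springer, 1977.

\bibitem{Mi} K. A. Mihailova, The occurrence problem for direct products of groups, {\it Dokl. Akad. Nauk SSSR} 119 (1958), 1103--1105.

\bibitem{Ol} A. Yu. Ol'shanskii, On subgroup distortion in finitely presented groups, {\it Sb. Math.} 188 (1997), 1617--1664.

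\bibitem{OAI} OpenAI, A universal group of type $F_\infty$, preprint, 23 September 2026, github.com/openai/math.

\bibitem{V} A. A. Vinogradov, On the free product of ordered groups, {\it Mat. Sbornik} 25(67) (1949), 163--168.

\end{thebibliography}

\end{document}
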